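\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\bR{{\mathbb R}}\def\bZ{{\mathbb Z}}\def\bE{{\mathbb E}}\def\bP{{\mathbb P}}
\def\bT{{\mathbb T}}\def\bV{{\mathbb V}}
\def\sN{{\cal N}}\def\sL{{\cal L}}\def\sR{{\cal R}}\def\sA{{\cal A}}\def\sW{{\cal W}}
\def\HK{\mathrm{HK}}\def\PHI{\mathrm{PHI}}\def\ii{\mathrm{i}}
\def\eps{\varepsilon}\def\<{\langle}\def\>{\rangle}
\def\wt{\widetilde}\def\wh{\widehat}

\begin{document}
\title{\bf Heat kernel estimates and parabolic Harnack inequalities with walk dimension less than two}
\author{Claude}
\date{Autonomous unpublished manuscript}
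\maketitle

\begin{abstract}
We ask which exponents $\beta>1$ can occur in two-sided estimates
$$p(t,x,y)\asymp t^{-d/\beta}\exp\big(-(|x-y|^\beta/t)^{1/(\beta-1)}\big)$$
for a diffusion on $\bR^d$. For symmetric diffusions the only one is $\beta=2$. Without symmetry, we prove that the exponents are exactly $1<\beta\le2$ when $d\ge3$, and only $\beta=2$ when $d=1$. The plane has its own threshold: every $\beta\in(4/3,2]$ occurs, and no $\beta\notin[4/3,2]$ does. The examples are scaling limits of operators $\Delta+b\cdot\nabla$ with $b$ smooth, bounded and divergence free. These operators satisfy two-sided heat kernel estimates and the parabolic Harnack inequality with scale function $r^2\wedge r^\beta$. This is the scale function of $\Delta+\Delta^{\beta/2}$, obtained here without any jumps.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Setting and some history}

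A \emph{heat kernel} on $\bR^d$ is a Borel function $p(t,x,y)\ge0$ such that, for all $s,t>0$ and $x,y\in\bR^d$,
$$\int p(t,x,z)\,dz=1,\qquad p(s+t,x,y)=\int p(s,x,z)p(t,z,y)\,dz .$$
We assume neither symmetry nor invariance of Lebesgue measure. For $\beta>1$, condition $\HK(\beta)$ means that for all $t,x,y$,
\begin{equation}\label{e:hkb}
\frac{c_1}{t^{d/\beta}}e^{-c_2(|x-y|^\beta/t)^{1/(\beta-1)}}\le p(t,x,y)\le
\frac{c_3}{t^{d/\beta}}e^{-c_4(|x-y|^\beta/t)^{1/(\beta-1)}} .
\end{equation}
The upper bound makes the associated Markov process $X$ a diffusion, by Kolmogorov's continuity criterion. The exponent $\beta$ is its \emph{walk dimension}.

For symmetric processes, estimates of this form are well understood on general metric measure spaces. Their stable characterizations go back to \cite{Gr,Sa,BB}. They were extended to Dirichlet forms having both a local and a jump part by Chen, Kumagai and Wang \cite{CKW}, and the cut-off Sobolev inequality has recently been replaced by a capacity bound in the local and the stable-like cases \cite{E,M2}. In the symmetric theory the walk dimension is determined by the space. On an $\alpha$-regular space with the chain condition it lies in $[2,\alpha+1]$ \cite{GHL}, and all these values occur \cite{B,M1}. On $\bR^d$ it equals $2$. The dichotomy theorem of \cite{GK} says that the only other self-similar form of a symmetric heat kernel is the stable-like one. Motion faster than Brownian is therefore associated with jumps. For instance, \cite{CKW} allows the scale function of the local part to have any lower index above $1$, but the scaling $r^2\wedge r^\beta$ with $\beta<2$ is produced there by operators such as $\Delta+\Delta^{\beta/2}$.

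It is natural to ask whether the bound $\beta\ge2$ comes from continuity of paths or from symmetry. A divergence free drift with a bounded or BMO stream matrix leaves the Harnack inequality with its Gaussian scaling \cite{O,SSSZ}. Drifts with growing stream matrices have long been predicted to give power-law superdiffusion \cite{BG}, and bounds on moments of the displacement were proved in \cite{BO,KO,LTV}. The closest earlier result is due to Armstrong, Bou-Rabee and Kuusi \cite{ABK}. For random flows and $\beta$ sufficiently close to $2$, they prove that the displacement has order $t^{1/\beta}$, together with H\"older estimates involving a random minimal scale. We know of no earlier diffusion on $\bR^d$ that satisfies \eqref{e:hkb}, or a scale invariant parabolic Harnack inequality, with $\beta<2$. Here is a special case of our results.

\begin{example}
There is a smooth, bounded, divergence free field $b$ on $\bR^3$ such that the density of $dX_t=b(X_t)\,dt+\sqrt2\,dW_t$ is comparable to $t^{-3/1.01}$ whenever $t\ge1$ and $|x-y|\le t^{1/1.01}$. The process is almost ballistic from every starting point, and yet it satisfies a parabolic Harnack inequality in every ball. No divergence free field on $\bR^2$ gives the corresponding estimate $\HK(r^2\wedge r^{1.01})$ defined below.
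\end{example}

The proofs have four main ingredients.
\begin{itemize}
\item[(i)] We renormalize a whole family of transition kernels, indexed by the drift coming from larger scales. The induction hypothesis includes a Lipschitz bound in that drift. Renormalization of transition kernels was used for random media in \cite{BK}, and iterated homogenization of shear flows in \cite{BO,AV}.
\item[(ii)] At each scale we add fast flows in disjoint straight pipes, as in the Mikado flows of \cite{DS}. The larger-scale drift is routed along these pipes, so it does not sweep particles out of them. This allows every $\beta>1$ when $d\ge3$. In the plane pipes cannot cross, and we alternate the two directions.
\item[(iii)] A local limit theorem resets all constants to Gaussian values after each step, so that nothing accumulates over the scales. It rests on a hypocoercive estimate in the manner of \cite{DMS}, on the method of Davies \cite{Da}, and on the Nagaev--Guivarc'h spectral method \cite{HH}.
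\item[(iv)] To any planar process satisfying $\HK(\beta)$ with $\beta<2$ we attach a stream function with H\"older exponent $2-\beta$. If $2-\beta>2/3$, this function is conserved by the process, which is impossible. The exponent $2/3$ plays a similar role for H\"older maps in \cite{Z}.
\end{itemize}

\subsection{Heat kernel estimates}

Let $\sW_d$ be the set of $\beta>1$ for which some heat kernel on $\bR^d$ satisfies $\HK(\beta)$.

\begin{theorem}\label{T:main}
We have
$$\sW_1=\{2\},\qquad (4/3,2]\subset\sW_2\subset[4/3,2],\qquad \sW_d=(1,2]\quad\hbox{for }d\ge3 .$$
The examples can be taken jointly continuous and with Lebesgue measure invariant.
\end{theorem}

We do not know whether $4/3\in\sW_2$. This is the only case left undecided.

The existence part follows from a statement about smooth operators with general scale functions. Let $\phi$ be an increasing homeomorphism of $[0,\infty)$ with $\phi(r)=r^2$ for $r\le1$ and
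\begin{equation}\label{e:phi}
c\,(R/r)^{\beta_1}\le\phi(R)/\phi(r)\le C\,(R/r)^{\beta_2}\quad\hbox{for }1\le r\le R,
\end{equation}
where $1<\beta_1\le\beta_2<2$. Put $\psi=\phi^{-1}$ and
$$\Phi(t,r)=\sup_{s>0}\big\{r/s-t/\phi(s)\big\}.$$
By \cite[Lemma 2.2]{CKW}, $\Phi(at,r)$ is comparable to $\Phi(t,r)$ for each fixed $a>0$.

\begin{definition}
Condition $\HK(\phi)$ holds if for all $t,x,y$,
$$c_1\psi(t)^{-d}e^{-c_2\Phi(t,|x-y|)}\le p(t,x,y)\le c_3\psi(t)^{-d}e^{-c_4\Phi(t,|x-y|)} .$$
\end{definition}

This is the estimate denoted by $p^{(c)}$ in \cite{CKW}. With $r^\beta$ in place of $\phi(r)$ it becomes \eqref{e:hkb}.

\begin{theorem}\label{T:drift}
Suppose that $d\ge3$, or that $d=2$ and $\beta_1>4/3$. There is a divergence free field $b$ on $\bR^d$, bounded together with all its derivatives, such that the heat kernel of $\sL=\Delta+b\cdot\nabla$ satisfies $\HK(\phi)$.
\end{theorem}

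\subsection{Parabolic Harnack inequalities}

\begin{definition}
The operator $\sL$ satisfies $\PHI(\phi)$ if there is a constant $C$ with the following property. For all $x_0$ and $R>0$, every non-negative solution of $\partial_tu=\sL u$ in $(0,4\phi(R))\times B(x_0,2R)$ satisfies
$$\sup_{(\phi(R),2\phi(R))\times B(x_0,R)}u\le C\inf_{(3\phi(R),4\phi(R))\times B(x_0,R)}u .$$
\end{definition}

\begin{theorem}\label{T:phi}
The operators of Theorem \ref{T:drift} satisfy $\PHI(\phi)$. On the other hand, let $1<\beta<4/3$. Then there is no smooth, bounded, divergence free $b$ on $\bR^2$ for which $\Delta+b\cdot\nabla$ satisfies $\HK(r^2\wedge r^\beta)$.
\end{theorem}

Section \ref{S:2} states the induction hypothesis, and Section \ref{S:3} proves that one renormalization step preserves it. Theorem \ref{T:drift} is proved in Section \ref{S:4}. Section \ref{S:5} contains the necessary conditions and ends with the proofs of Theorems \ref{T:main} and \ref{T:phi}. Section \ref{S:6} gives an application to diffusions with jumps.

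We write $\|\cdot\|$ and $\<\cdot,\cdot\>$ for the norm and inner product of $L^2(\bR^d)$. Products and quotients of vectors are taken coordinatewise, and $[\rho]=\rho_1\cdots\rho_d$. A kernel $K$ is identified with the operator $f\mapsto\int K(\cdot,y)f(y)\,dy$, and $K^*(x,y)=K(y,x)$. It is \emph{doubly stochastic} if $K\ge0$ and $K1=K^*1=1$. The notation $A\lesssim B$ means $A\le CB$. In Sections \ref{S:2} and \ref{S:3} these constants do not depend on the large parameter $m$ or on the kernels.

\section{Preliminaries}\label{S:2}

\subsection{A family of seminorms}

For $\rho\in(0,\infty)^d$, let $\Pi_\rho$ be the Fourier projection onto $\{|\rho\xi|\le1\}$, and set
$$\sN_\rho(f)^2=\int(1\wedge|\rho\xi|^2)|\wh f(\xi)|^2\,d\xi=\|f-\Pi_\rho f\|^2+\|\rho\nabla\Pi_\rho f\|^2 .$$
When $\rho=(1,\dots,1)$ we write $\sN(f)$ and $\wt f=\Pi_\rho f$. By Plancherel's theorem, $\sN(f)\le\|\nabla f\|$, and $\sN(f)^2$ is comparable to $\iint_{|x-y|\le1}|f(x)-f(y)|^2\,dx\,dy$.

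\begin{lemma}\label{L:form}
Let $K$ be doubly stochastic.
\begin{itemize}
\item[\rm(i)] Suppose that $\sup_x\int K(x,y)|(y-x)/\rho|^2dy\le A$, and likewise for $K^*$. Then each of
$$\iint K(x,y)|f(x)-f(y)|^2\,dx\,dy,\qquad\|Kf-f\|^2,\qquad\|f\|^2-\|Kf\|^2$$
is at most $C(d)(1+A)\sN_\rho(f)^2$.
\item[\rm(ii)] If $K(x,y)\ge c_0$ for $|x-y|\le1$, then $\|f\|^2-\|Kf\|^2\ge c(d)c_0^2\,\sN(f)^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Rescale so that $\rho=(1,\dots,1)$. The double integral for $f-\wt f$ is at most $4\|f-\wt f\|^2$. For $\wt f$ we use the pointwise inequality $|\wt f(x)-\wt f(y)|\lesssim|x-y|(G(x)+G(y))$, where $G$ is the maximal function of $|\nabla\wt f|$ (see \cite{Ha}), together with $\|G\|\lesssim\|\nabla\wt f\|$. The second quantity is bounded by the first, by Jensen's inequality. Finally,
$$\|f\|^2-\|Kf\|^2=\frac12\iint(K^*K)(y,z)|f(y)-f(z)|^2\,dy\,dz .$$
The kernel $K^*K$ has second moments at most $4A$ in case (i). In case (ii) it is at least $c(d)c_0^2$ on $\{|y-z|\le1\}$.
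\end{proof}

\subsection{Good families of kernels}

From here to the end of Section \ref{S:4}, $d\ge2$. A \emph{Manhattan field} is a bounded measurable field $V=(V^1,\dots,V^d)$ such that $V^i$ does not depend on $x_i$. It is divergence free, so $V\cdot\nabla$ is skew-symmetric on $H^1$. Let $R_i$ be the reflection of the $i$-th coordinate, and put $\vartheta_iV(x)=-R_iV(R_ix)$.

Fix $\sigma\in(0,1/2)$ and a large number $m$. Let $\bV$ be the set of Manhattan fields with $\|V\|_\infty:=\max_i\|V^i\|_\infty\le m^{-\sigma}$. The constant $C_0$ below depends only on $d$. It is chosen large enough for Lemma \ref{L:base} and for the last paragraph of Section \ref{S:3}.

\begin{definition}\label{D:good}
A family $(T^V)_{V\in\bV}$ of doubly stochastic kernels is \emph{good} if the following hold.
\begin{itemize}
\item[(G1)] For $T=T^V$ and for $T=(T^V)^*$,
$$C_0^{-1}{\bf1}_{\{|x-y|\le1\}}\le T(x,y)\le C_0,\qquad\int T(x,y)|x-y|^2e^{|x-y|/\sqrt m}\,dy\le C_0 .$$
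\item[(G2)] For $V,V'\in\bV$ and $f,g\in L^2$,
$$\big|\<(T^{V'}-T^V)f,g\>-\<(V'-V)\cdot\nabla\wt f,\wt g\>\big|\le m^\sigma\|V'-V\|_\infty\,\sN(f)\sN(g).$$
\item[(G3)] $T^{\vartheta_iV}(x,y)=T^V(R_iy,R_ix)$ for every $i$. There is $a\in(0,1]^d$ such that $T^{V(\cdot+z)}(x,y)=T^V(x+z,y+z)$ for all $z\in a\bZ^d$.
\end{itemize}
\end{definition}

We use Aronson's theorem \cite{Ar} in the following form. If $V$ is measurable and $\|V\|_\infty\le1$, then $\Delta+V\cdot\nabla$ has a continuous heat kernel $p^V$. For $t\le1$ it satisfies two-sided Gaussian bounds with constants depending only on $d$.

\begin{lemma}\label{L:base}
For large $m$, the family $T^V=p^V(1,\cdot,\cdot)$ is good.
\end{lemma}

\begin{proof}
The adjoint of $\Delta+V\cdot\nabla$ is $\Delta-V\cdot\nabla$. This gives double stochasticity and (G3), and Aronson's theorem gives (G1).

Let $Z=V'-V$, $u_s=P_s^Vf$ and $g_s=(P^{V'}_{1-s})^*g$, where $P^V_s$ is the semigroup. By Duhamel's formula, the expression inside the absolute value in (G2) equals
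$$\int_0^1\big(\<Z\cdot\nabla u_s,g_s-\wt g\>-\<u_s-\wt f,Z\cdot\nabla\wt g\>\big)\,ds .$$
Lemma \ref{L:form} gives $\|u_s-\wt f\|\lesssim\sN(f)$, $\|g_s-\wt g\|\lesssim\sN(g)$ and $2\int_0^1\|\nabla u_s\|^2ds=\|f\|^2-\|u_1\|^2\lesssim\sN(f)^2$. So (G2) holds with a dimensional constant in place of $m^\sigma$.
\end{proof}

\begin{lemma}\label{L:flux}
Let $(T^V)$ be good, $V\in\bV$ and $T=T^V$. For $f\in L^2$ and $g\in H^1$,
\begin{equation}\label{e:flux}
\<(T-I)f,g\>=\<V\cdot\nabla\wt f,g\>+O\big(\sN(f)\|\nabla g\|\big)=-\<f,V\cdot\nabla g\>+O\big(\sN(f)\|\nabla g\|\big).
\end{equation}
The same holds for $T^*$, with $-V$ in place of $V$.
\end{lemma}

\begin{proof}
The kernel $T^0$ is $a\bZ^d$-periodic, and the non-zero dual frequencies have modulus at least $2\pi$. So between functions with spectrum in the unit ball, $T^0$ acts as the multiplier $t(\xi)$, the mean over $x$ of $\int T^0(x,y)e^{\ii\xi\cdot(y-x)}dy$. By (G3), $t(\xi)=t(-R_i\xi)$ for all $i$. Since $d\ge2$, this gives $\nabla t(0)=0$, and then $|t(\xi)-1|\lesssim|\xi|^2$ by (G1). Thus $|\<(T^0-I)\wt f,\wt g\>|\lesssim\sN(f)\sN(g)$.

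By Lemma \ref{L:form}(i), the tildes can be removed from this bound. Now (G2) yields
$$|\<(T-I)f,g\>-\<V\cdot\nabla\wt f,\wt g\>|\lesssim\sN(f)\sN(g).$$
By skew-symmetry, the same holds for $T^*$ and $-V$. The two forms in \eqref{e:flux} follow from $\|g-\wt g\|\le\|\nabla g\|$ and $\|f-\wt f\|\le\sN(f)$.
\end{proof}

\section{One renormalization step}\label{S:3}

Fix a small $\delta>0$ and put
$$N=\lfloor m^\delta\rfloor,\qquad\Lambda=(\log m)^5,\qquad n_0=\lceil m^2(\log m)^2\rceil,\qquad n=Nn_0 .$$
We write $A\preceq B$ if $A\lesssim N^qB$ for an exponent $q$ that depends only on $d$. All statements are for $m$ large. All $o(1)$ terms refer to $m\to\infty$, and are uniform in the good family and in the choices made below.

\subsection{Pipes and routing}

Let $(T^V)$ be good. Choose a set $I$ of \emph{active} directions: $I=\{1,\dots,d\}$ if $d\ge3$, and $I=\{1\}$ or $\{2\}$ if $d=2$. Choose speeds
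\begin{equation}\label{e:v}
v_i\in[m^{-1},m^{-\sigma}/2]\quad\hbox{for }i\in I .
\end{equation}
Set $v_i=m^{-1}$ for $i\notin I$. Let $\rho_i=m^2v_i$, so that $m\le\rho_i\le m^2$.

Choose $w_l\in[m,m+1]\cap a_l\bZ$. Fix, once and for all, non-zero smooth odd $1$-periodic functions $\chi_1,\dots,\chi_d$. We require that $|\chi_i|\le1$, that their supports be disjoint, and that they vanish near $\bZ$. For $i\in I$ let
$$s_i(x)=\prod_{l\ne i}\chi_i(x_l/w_l),\qquad U=\sum_{i\in I}v_is_ie_i ,$$
and let $c_i>0$ be the mean of $s_i^2$. The field $U$ is Manhattan and $w\bZ^d$-periodic, and $\vartheta_lU=U$ for all $l$. The functions $s_i$, $i\in I$, have disjoint supports: if $i\ne j$ are active, then $d\ge3$, and any third coordinate separates them.

For a Manhattan field $W$, let $\overline W$ be its average over the cells of the grid $w\bZ^d$, and define
$$(\sR W)^i=c_i^{-1}s_i^2\,\overline W^i\quad(i\in I),\qquad(\sR W)^i=W^i\quad(i\notin I).$$
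The map $\sR$ preserves Manhattan fields and commutes with each $\vartheta_l$ and with translations by $w\bZ^d$. The active components of $\sR W$ are smooth, because $s_i$ vanishes near the faces across which $\overline W^i$ jumps.

Put $\|W\|_v=\max_i\|W^i\|_\infty/v_i$. We only consider fields with $\|W\|_v\le m^{-\sigma}$. For these, $V=U+\sR W$ satisfies $|V^i|\le2v_i$ and lies in $\bV$. We write
$$S=S_W=T^{U+\sR W}.$$
Lemmas \ref{L:hypo}--\ref{L:loc} use only (G1), \eqref{e:flux} and the form of $V$. They therefore hold for $S^*$ too, after replacing $s_i$ and $W$ by their negatives.

\subsection{Decay of oscillations}

\begin{lemma}\label{L:hypo}
There is a quadratic form $H$ with $\frac12\|f\|^2\le H(f)\le2\|f\|^2$ such that, with $\eps=\|W\|_v$,
\begin{equation}\label{e:hypo}
H(Sf)\le H(f)-cm^{-2}\sN_\rho(f)^2+C\eps m^{-2}\|f\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $P$ be the Fourier projection onto $\{|\xi|\le1/m\}$, so that $\|f-Pf\|\le m\sN(f)$. If $\zeta$ is smooth, $w\bZ^d$-periodic and of mean zero, then its frequencies have modulus greater than $2/m$. Hence $P(\zeta Pf)=0$ and
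\begin{equation}\label{e:P}
\|P(\zeta f)\|\le m\|\zeta\|_\infty\sN(f).
\end{equation}
For $i\in I$, let $\Psi_i$ be the multiplier $\ii\rho_i\xi_i(1+|\rho\xi|^2)^{-1}{\bf1}_{\{|\xi|\le1/m\}}$. It is real and skew-adjoint, and
$$\|\Psi_if\|+\|\rho\nabla\Psi_if\|\le2\big(\sN_\rho(f)\wedge\|Pf\|\big).$$
Define $B(f,g)=\sum_{i\in I}\<f,s_i\Psi_ig\>$, and let $h=(S-I)f$. Then
$$B(Sf,Sf)-B(f,f)=B(h,f)+B(f,h)+B(h,h).$$
By Lemma \ref{L:form}, $|B(h,h)|\lesssim\sN(f)^2$.

To estimate $B(h,f)$, apply \eqref{e:flux} with $g_i=s_i\Psi_if$, which satisfies $\|\nabla g_i\|\lesssim\sN_\rho(f)/m$. We have $\partial_is_i=0$, the active components $V^j$ with $j\ne i$ vanish on the support of $s_i$, and an inactive component is at most $\eps/m$. So $V\cdot\nabla g_i=v_is_i^2\partial_i\Psi_if$ up to an error of norm $O(\eps m^{-2}\|f\|)$. Using \eqref{e:P} with $\zeta=s_i^2-c_i$, we get
$$B(h,f)=m^{-2}\sum_{i\in I}c_iY_i+O\big(m^{-1}\sN(f)\sN_\rho(f)+\eps m^{-2}\|f\|^2\big),$$
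where
$$Y_i=\int_{|\xi|\le1/m}\frac{\rho_i^2\xi_i^2}{1+|\rho\xi|^2}|\wh f|^2\,d\xi .$$

Next, $B(f,h)=-\sum_i\<h,g_i'\>$ with $g_i'=\Psi_i(s_if)$. By \eqref{e:P}, $\|\rho\nabla g_i'\|\lesssim m\sN(f)$, and so $\|\nabla g_i'\|\lesssim\sN(f)$. Moreover,
$$|\<f,U\cdot\nabla g_i'\>|\le m^{-2}\sum_{j\in I}\|P(s_jf)\|\,\|\rho_j\partial_jg_i'\|\lesssim\sN(f)^2,$$
and $|\<f,\sR W\cdot\nabla g_i'\>|\lesssim\eps m^{-2}\|f\|^2$. Hence \eqref{e:flux} gives $|B(f,h)|\lesssim\sN(f)^2+\eps m^{-2}\|f\|^2$.

Since $\rho_i=m$ for $i\notin I$, we have $\sN_\rho(f)^2\lesssim\sum_{i\in I}Y_i+m^2\sN(f)^2$. Altogether,
$$B(Sf,Sf)-B(f,f)\ge cm^{-2}\sN_\rho(f)^2-C\sN(f)^2-C\eps m^{-2}\|f\|^2 .$$
By Lemma \ref{L:form}(ii), the form $H(f)=\|f\|^2-\kappa B(f,f)$ has the required properties when $\kappa>0$ is a small constant.
\end{proof}

\begin{lemma}\label{L:smooth}
We have $\sup_y\|S^{n_0}(\cdot,y)\|\lesssim[\rho]^{-1/2}$, and $\|(S-I)S^j\|_{2\to2}\lesssim m^{-2}$ for $j\ge n_0$.
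\end{lemma}

\begin{proof}
As $\sN_\rho(f)^2\ge\|f\|^2-\|\Pi_\rho f\|^2$ and $\eps\le m^{-\sigma}$, \eqref{e:hypo} gives
\begin{equation}\label{e:contr}
H(Sf)\le(1-cm^{-2})H(f)+Cm^{-2}\|\Pi_\rho f\|^2 .
\end{equation}
Iterate this from $f=S(\cdot,y)$, using $\|\Pi_\rho f\|^2\lesssim[\rho]^{-1}\|f\|_1^2$. The first claim follows, because $e^{-cn_0/m^2}$ is smaller than any power of $1/m$.

Now let $\|f\|=1$, $u_j=S^jf$ and $h_j=(S-I)u_j$, so that $h_{j+1}=Sh_j$. Testing \eqref{e:flux} with $g=\Pi_\rho g$ shows that $\|\Pi_\rho h_j\|\lesssim m^{-2}+m^{-1}\sN(u_j)$. Also $\sum_j\sN(u_j)^2\lesssim1$, by Lemma \ref{L:form}(ii). Iterating \eqref{e:contr} gives $H(h_j)\lesssim e^{-cj/m^2}+m^{-4}$.
\end{proof}

\subsection{Localization}

\begin{lemma}\label{L:loc}
For all $x$,
\begin{align*}
\int S^j(x,y)\exp\big(|(y-x)/\rho|/\Lambda\big)\,dy&\le2\qquad(1\le j\le n_0),\\
\int S^j(x,y)\exp\big(|(y-x)/\rho|/(N\Lambda)\big)\,dy&\le2\qquad(1\le j\le n).
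\end{align*}
\end{lemma}

\begin{proof}
The second bound follows from the first by the Markov property and Jensen's inequality.

Let $D(x)=\int S(x,y)(y-x)\,dy$. Let $\varphi$ be a smooth even probability density on the unit ball, and $\varphi_r=r^{-d}\varphi(\cdot/r)$. For $r\ge1$, apply \eqref{e:flux} with $g=\varphi_r(\cdot-x_0)$ and with $f(x)=(x-x_0)_i$, cut off smoothly between $B(x_0,2r)$ and $B(x_0,3r)$. Then $\sN(f)\|\nabla g\|\lesssim1/r$, and (G1) gives $|(S-I)f-D^i|\lesssim1/r$ on $B(x_0,r)$. Hence $\|\varphi_r*(D-V)\|_\infty\lesssim1/r$.

Let $R\in[m,2m)$ be a power of $2$. For $F\in W^{1,1}$ write
$$F=(F-\varphi_1*\varphi_1*F)+\sum_{r=1,2,4,\dots,R/2}(\varphi_r+\varphi_{2r})*(\varphi_r-\varphi_{2r})*F+\varphi_R*\varphi_R*F .$$
Since $D-V$ is bounded and $\|(\varphi_r-\varphi_{2r})*F\|_1\lesssim r\|\nabla F\|_1$, we obtain
\begin{equation}\label{e:DV}
\Big|\int(D-V)F\Big|\lesssim(\log m)\|\nabla F\|_1+m^{-1}\|F\|_1 .
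\end{equation}

Take $\alpha_i=\pm2/\rho_i$. Then $|\alpha|\lesssim m^{-1}$ and $|\alpha\cdot V|\lesssim m^{-2}$. Let $S_\alpha(x,y)=S(x,y)e^{\alpha\cdot(y-x)}$ and $E=S_\alpha-S$. By (G1) and Schur's test, $\|E\|_{2\to2}\lesssim m^{-1}$. Expanding the exponential to first order and using Lemma \ref{L:form}(i), we find
\begin{align*}
\<Sf,Ef\>&=\<\wt f,E\wt f\>+O\big(m^{-1}\sN(f)\|f\|\big)\\
&=\int(\alpha\cdot D)\wt f^{\,2}+O\big(m^{-1}\sN(f)\|f\|+m^{-2}\|f\|^2\big).
\end{align*}
By \eqref{e:DV} with $F=\wt f^{\,2}$ and Lemma \ref{L:form}(ii),
\begin{align*}
\|S_\alpha f\|^2&\le\|f\|^2-c\sN(f)^2+Cm^{-1}(\log m)\sN(f)\|f\|+Cm^{-2}\|f\|^2\\
&\le\big(1+Cm^{-2}(\log m)^2\big)\|f\|^2 .
\end{align*}
Since $\|S_\alpha(x,\cdot)\|\lesssim1$, it follows that $\|S_\alpha^j(x,\cdot)\|\le e^{C(\log m)^4}$ for $j\le n_0$. Sum over the $2^d$ choices of signs and apply the Cauchy--Schwarz inequality. As $[\rho]\le m^{2d}$, this gives
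$$\int S^j(x,y)e^{|(y-x)/\rho|}\,dy\le e^{C(\log m)^4}.$$
Jensen's inequality with the power $1/\Lambda$ completes the proof.
\end{proof}

\subsection{Dependence on the larger-scale drift}

\begin{lemma}\label{L:comp}
Let $S=S_W$, $S'=S_{W'}$, $\eps=\|W'-W\|_v$ and $2n_0\le k\le n$. Write $\bar f=\Pi_\rho f$. Then
$$\big|\<(S'^k-S^k)f,g\>-k\<(W'-W)\cdot\nabla\bar f,\bar g\>\big|\preceq\eps\,\sN_\rho(f)\sN_\rho(g).$$
In particular, $\|S'^k-S^k\|_{2\to2}\preceq\eps$.
\end{lemma}

\begin{proof}
Normalize $\sN_\rho(f)=\sN_\rho(g)=1$. For $0\le j<k$, set $u_j=S^jf$ and $g_j=(S'^*)^{k-1-j}g$. Lemmas \ref{L:loc} and \ref{L:form} give
\begin{equation}\label{e:uj}
\|u_j-\bar f\|+\|g_j-\bar g\|\preceq1,\qquad\sum_{j<k}\big(\sN(u_j)^2+\sN(g_j)^2\big)\preceq1 .
\end{equation}
We also have
\begin{equation}\label{e:time}
\|(S-I)u_j\|\preceq m^{-2}\quad\hbox{for }j\ge n_0 .
\end{equation}
To see this, let $f_0=n_0^{-1}\sum_{l<n_0}u_l$. Lemma \ref{L:smooth} applies to $f-f_0$, whose norm is $\preceq1$, while $(S-I)f_0=(u_{n_0}-f)/n_0$. In the same way, $\|(S'^*-I)g_j\|\preceq m^{-2}$ for $j<n_0$.

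Let $V=U+\sR W$, $V'=U+\sR W'$ and $Z=V'-V$. Then $|Z^i|\lesssim\eps v_i$, and hence $m^\sigma\|Z\|_\infty\lesssim\eps$. By (G2) and \eqref{e:uj},
$$\<(S'^k-S^k)f,g\>=\sum_{j<k}\<(S'-S)u_j,g_j\>$$
differs from $\sum_{j<k}\<Z\cdot\nabla\wt u_j,\wt g_j\>$ by $\preceq\eps$.

Suppose first that $j\ge n_0$, and put $h_j=\wt g_j-\bar g$. Then
$$\<Z\cdot\nabla\wt u_j,\wt g_j\>=\<Z\cdot\nabla\bar f,\bar g\>-\<\wt u_j-\bar f,Z\cdot\nabla\bar g\>+\<Z\cdot\nabla\wt u_j,h_j\>.$$
The middle term is $\preceq\eps m^{-2}$. For the last term we use that $Z$ is almost a multiple of $V$. Set
$$\eta=\sum_{i\in I}\frac{s_i\,(\overline{W'}^{\,i}-\overline W^i)}{c_iv_i+s_i\overline W^i},\qquad Z=\eta V+Z' .$$
The function $\eta$ is smooth, with $|\eta|\lesssim\eps$ and $|\nabla\eta|\lesssim\eps/m$. The active components of $Z'$ vanish, and so $|Z'|\lesssim\eps/m$. Also $\|h_j\|\preceq1$ and $\|\nabla h_j\|\le\sN(g_j)+1/m$. Apply \eqref{e:flux} with the test function $\eta h_j$, and then \eqref{e:time}:
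\begin{align*}
|\<Z\cdot\nabla\wt u_j,h_j\>|&\lesssim|\<(S-I)u_j,\eta h_j\>|+\sN(u_j)\big(\|\nabla(\eta h_j)\|+\eps m^{-1}\|h_j\|\big)\\
&\preceq\eps\big(m^{-2}+\sN(u_j)^2+\sN(g_j)^2\big).
\end{align*}
For $j<n_0$, exchange the roles of $(S,V,u_j,\bar f)$ and $(S'^*,-V',g_j,\bar g)$. Since $k\preceq m^2$, summing over $j$ shows that $\<(S'^k-S^k)f,g\>$ differs from $k\<Z\cdot\nabla\bar f,\bar g\>$ by $\preceq\eps$.

It remains to replace $Z$ by $W'-W$. Their inactive components agree. For $i\in I$, the function $\zeta=Z^i-(W'-W)^i$ is independent of $x_i$, is $O(\eps v_i)$, and has mean zero on every cell. Average it over the grid intervals one variable at a time, and take primitives of the successive differences. This writes $\zeta=\sum_{l\ne i}\partial_l\Theta_l$, with $\Theta_l$ independent of $x_i$ and $|\Theta_l|\lesssim m\eps v_i$. Therefore
$$|\<\zeta\,\partial_i\bar f,\bar g\>|=\Big|\sum_{l\ne i}\int\Theta_l\big(\partial_l\bar f\,\partial_i\bar g-\partial_i\bar f\,\partial_l\bar g\big)\Big|\lesssim\sum_{l\ne i}\frac{m\eps v_i}{\rho_i\rho_l}\lesssim\eps m^{-2}.$$
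This proves the first assertion. The second follows because $\|(W'-W)\cdot\nabla\bar f\|\lesssim\eps m^{-2}\sN_\rho(f)$ and $\sN_\rho(f)\le\|f\|$.
\end{proof}

\subsection{A local limit theorem for the periodic kernel}

Let $\gamma$ be the standard Gaussian density on $\bR^d$.

\begin{lemma}\label{L:llt}
There is a vector $\ell$ with
\begin{equation}\label{e:ell}
c\sqrt N\rho_i\le\ell_i\le C\Lambda\sqrt N\rho_i
\end{equation}
such that, for $Q=S_0^{\,n-2n_0}$ and for its adjoint, uniformly in $x$ and $y$,
$$[\ell]\,Q(x,y)=\gamma\big((y-x)/\ell\big)+o(1),\qquad\int Q(x,y)e^{2|(y-x)/\ell|}\,dy\le C_1 .$$
The constant $C_1$ depends only on $d$, and not on $C_0$.
\end{lemma}

\begin{proof}
Let $K=S_0^{n_0}$, so that $Q=K^{N-2}$. By (G3), $K$ is $w\bZ^d$-periodic and $K(x,y)=K(R_iy,R_ix)$. Give $\bT=\bR^d/w\bZ^d$ its normalized measure, and let $M$ denote the mean on $\bT$. For $z\in{\mathbb C}^d$, let $K_z$ be the operator on $\bT$ with kernel
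$$k_z(x,y)=[w]\sum_{h\in w\bZ^d}K(x,y+h)e^{z\cdot(y+h-x)} .$$

(1) \emph{Mixing and decay.} The argument of Lemma \ref{L:form}(ii), carried out on $\bT$, shows that $S_0$ contracts functions of mean zero in $L^2(\bT)$ by a factor $1-cm^{-2}$. By (G1), $S_0^2(x,y)\lesssim e^{-|x-y|/(2\sqrt m)}$, so the kernel of $S_0^2$ on $\bT$ is $O(m^d)$. It follows that
\begin{equation}\label{e:mix}
|k_0(x,y)-1|\le1/m .
\end{equation}
Let ${\cal B}=\prod_l[-\pi/w_l,\pi/w_l]$. For $\Omega\subset\cal B$, the operator $S_0$ preserves the functions in $L^2(\bR^d)$ with spectrum in $\Omega+2\pi\bZ^d/w$. Such functions satisfy $\sN_\rho(f)^2\ge\inf_\Omega(1\wedge|\rho\xi|^2)\|f\|^2$. Apply \eqref{e:hypo} with $\eps=0$ to their real and imaginary parts. By the Bloch decomposition and continuity in $\xi$,
\begin{equation}\label{e:gap}
\|K_{\ii\xi}^j\|_{L^2(\bT)\to L^2(\bT)}\le2\exp\big(-cj(1\wedge|\rho\xi|^2)\big)\quad\hbox{for }\xi\in{\cal B}.
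\end{equation}

(2) \emph{The leading eigenvalue.} By Lemma \ref{L:loc} and \eqref{e:mix}, for $|\rho z|\le1/(2\Lambda)$ we have
$$\|K_z-M\|\le4\Lambda|\rho z|+1/m$$
on both $L^\infty(\bT)$ and $L^2(\bT)$. We apply analytic perturbation theory to the rank one projection $M$. For $|\rho z|\le c/\Lambda$, it gives an analytic eigenvalue $\lambda(z)$ with $|\lambda(z)-1|\le1/10$, and a rank one projection $M_z$, such that on these spaces
$$K_z^j=\lambda(z)^jM_z+O(2^{-j}),\qquad\|M_z-M\|=O(\Lambda|\rho z|+1/m),$$
with absolute constants.

Since $k_z(x,y)=k_{-R_iz}(R_iy,R_ix)$, we have $\lambda(z)=\lambda(-R_iz)$ for all $i$. So $\log\lambda$ has zero gradient and a real diagonal Hessian at $0$. Cauchy's estimates give
$$\log\lambda(z)=\frac12\sum_ir_i^2z_i^2+O\big(\Lambda^3|\rho z|^3\big),\qquad|r_i^2|\lesssim\Lambda^2\rho_i^2 .$$
By \eqref{e:gap}, $|\lambda(\ii\xi)|\le e^{-c|\rho\xi|^2}$ near $0$, whence $r_i^2\ge c\rho_i^2$. We set $\ell=\sqrt N\,r$.

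For $z_i=\pm2/\ell_i$ we get $K_z^{N-2}1\le2e^{2d}$ when $m$ is large. Summing over the signs gives the moment bound. The bound for $Q^*$ follows by reflection.

(3) \emph{Fourier inversion.} Let $k^{(j)}_z$ be the kernel of $K_z^j$. Then
$$Q(x,y)=(2\pi)^{-d}\int_{\cal B}e^{-\ii\xi\cdot(y-x)}\,k^{(N-2)}_{\ii\xi}(x,y)\,d\xi .$$
As $|k_{\ii\xi}|\le k_0\le2$, \eqref{e:gap} bounds the integrand by $Ce^{-cN(1\wedge|\rho\xi|^2)}$. So the region $|\rho\xi|>\Lambda/\sqrt N$ contributes $o(1/[\ell])$.

Now let $|\rho\xi|\le\Lambda/\sqrt N$. Lemma \ref{L:loc} for $S_0^*$ gives $\|k_{\ii\xi}(\cdot,y)-k_0(\cdot,y)\|_{L^1(\bT)}\lesssim\Lambda^2/\sqrt N$. The operator $K_{\ii\xi}$ maps $L^1(\bT)$ to $L^\infty(\bT)$ with norm at most $2$. Hence $k^{(2)}_{\ii\xi}=1+O(\Lambda^2/\sqrt N)$ uniformly. Applying $K_{\ii\xi}^{N-4}$ and step (2),
$$k^{(N-2)}_{\ii\xi}(x,y)=e^{-|\ell\xi|^2/2}+O\big(\Lambda^6/\sqrt N\big).$$
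This region has volume $O(\Lambda^{2d}/[\ell])$ and contains $\{|\ell\xi|\le c\Lambda\}$. The local limit estimate follows.
\end{proof}

\subsection{Good $\Longrightarrow$ good}

For $\wh W\in\bV$, define
$$W^i(x)=\frac{\ell_i}n\wh W^i(x/\ell),\qquad\sA\wh W=U+\sR W,\qquad\wh T^{\wh W}(x,y)=[\ell]\,\big(T^{\sA\wh W}\big)^n(\ell x,\ell y).$$
By \eqref{e:ell}, $\ell_i/(nv_i)\lesssim\Lambda/\sqrt N$, and so
\begin{equation}\label{e:Wv}
\|W\|_v\le\|\wh W\|_\infty .
\end{equation}
Thus $T^{\sA\wh W}=S_W$ is one of the kernels studied above.

\begin{proposition}\label{P:step}
There is $\delta_0=\delta_0(d)>0$ with the following property. Let $\delta\le\delta_0\sigma$ and $m\ge m_0(d,\sigma,\delta)$. Then for every good family, and every choice of $I$ and of speeds as in \eqref{e:v}, the family $(\wh T^{\wh W})$ is good. The map $\sA:\bV\to\bV$ is a contraction with ratio at most $1/2$.
\end{proposition}

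\begin{proof}
The last assertion follows from \eqref{e:Wv} and $\|\sR W\|_\infty\lesssim m^{-\sigma}\|W\|_v$. Property (G3) holds with $w/\ell\in(0,1]^d$ in place of $a$, by the symmetries of $U$ and $\sR$.

For (G2), use Lemma \ref{L:comp} with $k=n$. Since $\rho_i\le\ell_i$, we have $\sN_\rho\le\sN_\ell$ and $\|\Pi_\rho f-\Pi_\ell f\|\le\sN_\ell(f)$. The functions $n(W'-W)\cdot\nabla\Pi_\rho f$ and $n(W'-W)\cdot\nabla\Pi_\ell f$ both have norm $\preceq\eps\sN_\ell(f)$. By skew-symmetry, Lemma \ref{L:comp} therefore remains true with $\ell$ in place of $\rho$. After rescaling and using \eqref{e:Wv}, this is (G2) with a constant $CN^q$. That constant is at most $m^\sigma$ if $\delta_0$ is small.

For (G1), let $S=S_W$ and $G=S^{n_0}QS^{n_0}$. Lemma \ref{L:smooth}, applied to $S$ and $S^*$, and Lemma \ref{L:comp} give
\begin{equation}\label{e:G}
\sup_{x,y}|S^n(x,y)-G(x,y)|\lesssim[\rho]^{-1}\|S^{n-2n_0}-Q\|_{2\to2}\preceq m^{-\sigma}/[\ell].
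\end{equation}
By Lemma \ref{L:loc}, for $S^{n_0}$ and its adjoint the mean of $|(y-x)/\ell|$ is $o(1)$, and the mean of $e^{2|(y-x)/\ell|}$ is at most $2$. So $G$ satisfies both conclusions of Lemma \ref{L:llt}, with $4C_1$ in place of $C_1$. Consequently $\wh T^{\wh W}(x,y)=\gamma(y-x)+o(1)$ uniformly.

In the moment integral of (G1), split at $|x-y|=N^2$. We may assume $N^2\le\sqrt m$. By \eqref{e:G}, the inner part is at most $C(d)C_1+CN^{q+2d+4}m^{-\sigma}$. The outer part is $o(1)$, since Lemma \ref{L:loc} gives $\int\wh T^{\wh W}(x,y)e^{|x-y|/(N\Lambda)}dy\le2$. The adjoint is treated in the same way. For small $\delta_0$ and large $m$, all three bounds in (G1) thus hold with a constant that depends only on $d$ and not on $C_0$. We take $C_0$ at least this large.
\end{proof}

\section{Two-sided heat kernel estimates}\label{S:4}

\subsection{Construction of the drift}

Let $\nu=1$ if $d\ge3$ and $\nu=2$ if $d=2$. The hypothesis of Theorem \ref{T:drift} says that $2\nu/(\nu+1)<\beta_1\le\beta_2<2$. We can therefore choose $\sigma$, and then $\delta\le\delta_0\sigma$, so small that
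\begin{equation}\label{e:exp}
-1<\frac{\nu(2+\delta)}{\beta}-(\nu+1)-\frac{\nu\delta}2<-\sigma\quad\hbox{for all }\beta\in[\beta_1,\beta_2].
\end{equation}

Start from the family $(T_0^V)$ of Lemma \ref{L:base}, and apply Proposition \ref{P:step} repeatedly. Step $k\ge0$ produces $(T_{k+1}^V)$ from $(T_k^V)$, together with a map $\sA_k$ and a vector $\ell^{(k)}$. If $d=2$, take $I=\{1\}$ for even $k$ and $I=\{2\}$ for odd $k$. Each direction is then active once in every $\nu$ steps. Put
$$\tau_k=n^k,\qquad L_k=\ell^{(0)}\cdots\ell^{(k-1)},\qquad L_0=(1,\dots,1).$$
Let $k_i$ be the first step at which $i$ is active, and $\kappa_i=L_{k_i}^i/\psi(\tau_{k_i})$. Whenever $i$ is active at step $k$, define the speed $v_i$ by
$$v_i\,m^{\nu+1}N^{\nu/2}L_k^i=\kappa_i\,\psi(\tau_{k+\nu}).$$
We claim that these speeds satisfy \eqref{e:v} and that, at every such step,
\begin{equation}\label{e:tune}
c^\nu\le\frac{L_k^i}{\kappa_i\psi(\tau_k)}\le(C\Lambda)^\nu ,
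\end{equation}
where $c\le1\le C$ are the constants of \eqref{e:ell}.

This is trivial for $k=k_i$. If \eqref{e:tune} holds at step $k$, then
$$v_i=m^{-(\nu+1)-\nu\delta/2+o(1)}\,\psi(\tau_{k+\nu})/\psi(\tau_k).$$
Since $n=m^{2+\delta+o(1)}$, \eqref{e:phi} and \eqref{e:exp} give \eqref{e:v} for large $m$, uniformly in $k$. Recall that $\rho_i=m^2v_i$ in an active step and $\rho_i=m$ in an inactive one. So \eqref{e:ell} gives \eqref{e:tune} at step $k+\nu$. This proves the claim.

Now fix $m$, and allow constants to depend on it. By \eqref{e:tune}, $L_k^i$ is comparable to $r_k:=\psi(\tau_k)$ for all $i$ and $k$. The maps $\sA_k$ are uniform contractions, so the limits
$$V_k=\lim_{j\to\infty}\sA_k\sA_{k+1}\cdots\sA_{k+j}0\in\bV$$
exist and satisfy $V_k=\sA_kV_{k+1}$. Set $b=V_0$. Every direction is active at step $0$ or at step $1$, so $b$ is smooth with bounded derivatives.

Let $p$ be the heat kernel of $\Delta+b\cdot\nabla$. By induction, $T_k^{V_k}(x,y)=[L_k]\,p(\tau_k,L_kx,L_ky)$. Hence (G1) gives, for $p$ and for its adjoint,
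\begin{equation}\label{e:disc}
cr_k^{-d}{\bf1}_{\{|x-y|\le cr_k\}}\le p(\tau_k,x,y)\le Cr_k^{-d},\qquad\int p(\tau_k,x,y)e^{c|x-y|/r_k}\,dy\le C .
\end{equation}
By Aronson's theorem, \eqref{e:disc} also holds for negative integers $k$, with $\tau_k=n^k$ and $r_k=\psi(\tau_k)$.

\subsection{\eqref{e:disc} $\Longrightarrow\HK(\phi)$}

\noindent{\bf Proof of Theorem \ref{T:drift}.}
Given $t>0$, write $t=\sum_{k\le k_0}j_k\tau_k$ in base $n$, with $j_{k_0}\ge1$. By Jensen's inequality, an increment over time $\tau_k$ satisfies $\bE^xe^{c|X_{\tau_k}-x|/r_{k_0}}\le C^{r_k/r_{k_0}}$. Since $\sum_{k\le k_0}r_k\lesssim r_{k_0}$, the Markov property and Fatou's lemma give
\begin{equation}\label{e:expm}
\bE^xe^{c|X_t-x|/\psi(t)}\le C .
\end{equation}
Also $p(t,x,y)\le\sup p(\tau_{k_0},\cdot,\cdot)\lesssim\psi(t)^{-d}$.

For $s>0$, cut $[0,t]$ into $\lceil t/\phi(s)\rceil$ equal intervals. Then \eqref{e:expm} gives $\bE^xe^{c|X_t-x|/s}\le e^{C(1+t/\phi(s))}$. Optimizing over $s$ yields
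$$\bP^x(|X_t-x|\ge r/2)\lesssim e^{-c\Phi(t,r)},$$
and the same holds for the adjoint process. In the Chapman--Kolmogorov integral for $p(2t,x,y)$, the intermediate point is at distance at least $|x-y|/2$ from $x$ or from $y$. The upper bound in $\HK(\phi)$ follows.

For the lower bound, take a large constant $J$. Choose $k$ with $J\tau_k\le t<Jn\tau_k$, and let $j=\lfloor t/\tau_k\rfloor$. Chaining \eqref{e:disc} along a segment gives $p(j\tau_k,z,y)\ge c(J)r_k^{-d}$ for $|z-y|\le c'jr_k$, where $c'$ does not depend on $J$. By \eqref{e:expm}, in the remaining time $t-j\tau_k$ the process moves at most $Cr_k$ with probability at least $1/2$. Since $\psi(t)\lesssim j^{1/\beta_1}r_k$ and $\beta_1>1$, we have $c'jr_k\ge3\psi(t)+Cr_k$ if $J$ is large. Thus
$$p(t,x,y)\ge c\,\psi(t)^{-d}\quad\hbox{for }|x-y|\le3\psi(t).$$
For general $r=|x-y|$, let $j$ be the least positive integer with $r/j\le\psi(t/j)$. Chaining in $j$ steps gives $p(t,x,y)\ge c^j\psi(t)^{-d}$. If $j\ge2$, the choice $s=\psi(t/(j-1))$ shows that $\Phi(t/2,r)\ge(j-1)/2$. So $j\lesssim1+\Phi(t,r)$, and the lower bound follows. \qed

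\subsection{$\HK(\phi)\Longrightarrow\PHI(\phi)$, and scaling limits}

In this subsection, $b$ is any smooth, bounded, divergence free field, and $\sL=\Delta+b\cdot\nabla$.

\begin{proposition}\label{P:phi}
If $\HK(\phi)$ holds, then $\sL$ and $\sL^*=\Delta-b\cdot\nabla$ satisfy $\PHI(\phi)$.
\end{proposition}

\begin{proof}
We follow the balayage argument used for symmetric diffusions in \cite{BGK}. The adjoint kernel also satisfies $\HK(\phi)$, so it suffices to treat $\sL$. Let $B=B(x_0,2R)$ and $B'=B(x_0,3R/2)$, and let $p^B$ be the Dirichlet heat kernel of $B$.

Since $\Phi(s,r)\ge r/\psi(s)-1$, we have $p(s,z,y)\lesssim|z-y|^{-d}$ for all $s$. So the Dynkin--Hunt formula gives $p^B(t,x,y)\ge p(t,x,y)-CR^{-d}$ for $x,y\in B(x_0,7R/4)$. The right side is at least $c\psi(t)^{-d}$ if $|x-y|\le\psi(t)$ and $t/\phi(R)$ is small. Chaining along a segment in a bounded number of steps, we get
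\begin{equation}\label{e:pB}
p^B(t,x,y)\ge cR^{-d}\quad\hbox{for }x,y\in\overline{B'},\ \phi(R)\le t\le4\phi(R).
\end{equation}

Let $u\ge0$ be a solution, and put $s_0=\phi(R)/2$. For $t>s_0$, let $\hat u=u$ on $\overline{B'}$. On $B\setminus\overline{B'}$, let $\hat u$ be the solution with values $u$ on $\partial B'$, and $0$ on $\partial B$ and at time $s_0$. By the maximum principle, $\hat u\le u$. Hence the outward normal derivative of $\hat u$ jumps downwards across $\partial B'$, and $(\partial_t-\sL)\hat u$ is a non-negative measure carried by $\partial B'$. It follows that
$$u(t,x)=\int_{\{s<t\}}p^B(t-s,x,y)\,\omega(ds,dy)\quad\hbox{for }x\in B',$$
with $\omega\ge0$ carried by $(\{s_0\}\times B')\cup([s_0,\infty)\times\partial B')$.

Let $(t_1,x_1)$ and $(t_2,x_2)$ lie in the earlier and the later cylinder of $\PHI(\phi)$. For $(s,y)$ in this set with $s<t_1$, either $t_1-s\ge s_0$ or $|x_1-y|\ge R/2$. So \eqref{e:pB} gives
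$$p^B(t_1-s,x_1,y)\lesssim R^{-d}\lesssim p^B(t_2-s,x_2,y).$$
Integrating against $\omega$ proves the inequality.
\end{proof}

\begin{proposition}\label{P:limit}
If $1<\beta<2$ and $\sL$ satisfies $\HK(r^2\wedge r^\beta)$, then there is a continuous, doubly stochastic heat kernel satisfying $\HK(\beta)$.
\end{proposition}

\begin{proof}
For $R\ge1$, let $p_R(t,x,y)=R^dp(R^\beta t,Rx,Ry)$. These kernels satisfy $\HK(\phi_R)$ with fixed constants, where $\phi_R(s)=(R^{2-\beta}s^2)\wedge s^\beta$. As $R\to\infty$, $\phi_R(s)$ increases to $s^\beta$. The corresponding functions $\Phi_R(t,r)$ increase to a constant multiple of $(r^\beta/t)^{1/(\beta-1)}$.

Proposition \ref{P:phi} and the usual oscillation argument show that the $p_R$ are locally equicontinuous in $(t,x,y)$. Take a locally uniform limit along a subsequence. The upper bounds dominate the tails uniformly in $R$. So the limit is doubly stochastic and satisfies the Chapman--Kolmogorov equation and \eqref{e:hkb}.
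\end{proof}

\section{Implications of heat kernel estimates}\label{S:5}

In this section $d\ge1$, and $p$ is an arbitrary heat kernel satisfying $\HK(\beta)$. Let $P_t$ be its semigroup. We write $r=t^{1/\beta}$ and $\sN_r=\sN_{(r,\dots,r)}$.

\subsection{$\HK(\beta)\Longrightarrow\beta\le2$}

The functions $T^{-1}\int_0^T\!\int p(t,x,\cdot)\,dx\,dt$ are bounded between two positive constants. Let $h$ be a weak-$*$ limit point of them as $T\to\infty$. Since $P_s$ is bounded on $L^1$, the measure $\mu=h\,dx$ is invariant.

Fix $g\in C_c(\bR^d)$, and let $u_s=P_s^*g$, where the adjoint is taken in $L^2(\mu)$. Constants may depend on $g$. The operator $P_t^*$ is Markov and preserves $\mu$. Its kernel $h(x)p(t,x,y)/h(y)$ is at least $cr^{-d}$ for $|x-y|\le r$. As in Lemma \ref{L:form}(ii),
$$\|u\|_{L^2(\mu)}^2-\|P_t^*u\|_{L^2(\mu)}^2\ge c\,\sN_r(u)^2 .$$
Hence, for $t=2^{-k}$,
\begin{equation}\label{e:diss}
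\sum_{0\le j<1/t}\sN_r(u_{jt})^2\lesssim1 .
\end{equation}

\begin{proposition}\label{P:two}
We have $\beta\le2$.
\end{proposition}

\begin{proof}
Take $g\ge0$, not identically zero. For $s\in[0,1]$, the functions $u_s$ are bounded in $L^1$ and have mass at least $c$ in a fixed ball. For $0<\lambda\le1$,
$$\|u\|^2\le\lambda^{-2}\sN(u)^2+C\lambda^d\|u\|_1^2 .$$
Taking $\lambda$ small shows that $\sN(u_s)\ge c$. Since $\sN_r\ge r\sN$ for $r\le1$, \eqref{e:diss} gives $r^2/t\lesssim1$ as $t\to0$.
\end{proof}

\subsection{The stationary flux}

Assume from now on that $\beta<2$. For $t>0$, define
$$J_t(x)=\frac1t\int_0^1\!\!\int h(x-\theta z)\,p\big(t,x-\theta z,x+(1-\theta)z\big)\,z\,dz\,d\theta .$$
For a test field $\omega$, this means that
$$t\int J_t\cdot\omega=\bE^\mu\int_{[X_0,X_t]}\omega ,$$
where the line integral is taken along the segment. By invariance of $\mu$, $J_t$ is divergence free. The upper bound in \eqref{e:hkb} gives $|J_t|\lesssim r/t=r^{1-\beta}$.

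Put $E_t=t^{-1/2}(\log(1/t))^d$.

\begin{lemma}\label{L:star}
Let $t\le s\le1$ be powers of $2$, with $t\le1/4$. For every $z\in\bR^d$,
\begin{equation}\label{e:L1}
\sum_{j<1/t}\|u_{jt}(\cdot+z)-u_{jt}\|_1\lesssim(1+|z|/r)E_t .
\end{equation}
For every Lipschitz function $F$,
\begin{equation}\label{e:star}
\Big|\int g\,(P_sF-F)\,d\mu-t\sum_{j<s/t}\int u_{jt}\,J_t\cdot\nabla F\,dx\Big|\lesssim rE_t\|\nabla F\|_\infty .
\end{equation}
\end{lemma}

\begin{proof}
Let $R=(\log(1/t))^2$. By \eqref{e:hkb}, the $L^1$ norm of $u_{jt}$ outside $B(0,R)$ is $O(t)$. Plancherel's theorem gives $\|u(\cdot+z)-u\|\le2(1+|z|/r)\sN_r(u)$. So the $j$-th term in \eqref{e:L1} is $O\big(R^{d/2}(1+|z|/r)\sN_r(u_{jt})+t\big)$. Now \eqref{e:L1} follows from \eqref{e:diss} and the Cauchy--Schwarz inequality.

Next, $\int g(P_sF-F)\,d\mu=\sum_{j<s/t}\int u_{jt}(P_tF-F)\,d\mu$. Integrating $\nabla F$ along segments, we find that $\int u(P_tF-F)\,d\mu-t\int uJ_t\cdot\nabla F\,dx$ equals
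$$\int_0^1\!\!\iint h(x)p(t,x,x+z)\big(u(x)-u(x+\theta z)\big)\nabla F(x+\theta z)\cdot z\,dx\,dz\,d\theta .$$
Sum over $j$, and use \eqref{e:L1} and the upper bound in \eqref{e:hkb}.
\end{proof}

\begin{lemma}\label{L:const}
Suppose that $|F(x)-F(y)|\lesssim|x-y|^\kappa+|x-y|$ with $\beta/2<\kappa\le1$. If $P_sF=F$ a.e.\ for all $s=2^{-k}$, then $F$ is constant.
\end{lemma}

\begin{proof}
For a.e.\ $x$ and all such $s$, the sequence $(F(X_{js}))_j$ is a $\bP^x$-martingale. Hence
$$\bE^x\big(F(X_1)-F(x)\big)^2\lesssim s^{-1}s^{2\kappa/\beta},$$
which tends to $0$ with $s$. The conclusion follows because $p(1,x,\cdot)>0$.
\end{proof}

\subsection{The line and the plane}

\begin{proposition}\label{P:plane}
If $d=1$, then $\beta\ge2$. If $d=2$, then $\beta\ge4/3$.
\end{proposition}

\begin{proof}
Suppose that $\beta<2$. By invariance of $\mu$, $2t\int(J_t-J_{2t})\cdot\omega$ is the $\bE^\mu$-mean of the integral of $\omega$ around the triangle with vertices $X_0,X_t,X_{2t}$.

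If $d=1$, this integral vanishes, so $J_t=J_{2t}$. As $|J_t|\lesssim t^{1/\beta-1}\to0$ when $t\to\infty$, we get $J_t=0$. Since $rE_t\to0$ as $t\to0$, \eqref{e:star} shows that $F(x)=x$ satisfies $P_sF=F$ a.e. This contradicts Lemma \ref{L:const}.

Now let $d=2$, and suppose that $\beta<4/3$. By Green's formula,
$$J_t-J_{2t}=(2t)^{-1}\nabla^\perp A_t .$$
Here $A_t(y)$ is the $\bE^\mu$-mean of the indicator that the triangle contains $y$, signed according to its orientation. By \eqref{e:hkb},
$$|A_t(y)|\lesssim\int\bP^x\big(|X_t-x|+|X_{2t}-x|\ge|y-x|\big)\,dx\lesssim r^2 .$$
Choose a Lipschitz function $K_1$ with $\nabla^\perp K_1=J_1$. For $t=2^{-k}<1$, put $K_t=K_{2t}+A_t/(2t)$. Then $\nabla^\perp K_t=J_t$, and $K_t$ converges uniformly to a function $K$, with
\begin{equation}\label{e:K}
\|\nabla K_t\|_\infty\lesssim r^{1-\beta},\qquad\|K_t-K\|_\infty\lesssim r^{2-\beta}.
\end{equation}
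Choosing $r$ comparable to $|x-y|\wedge1$ gives $|K(x)-K(y)|\lesssim|x-y|^{2-\beta}+|x-y|$.

Apply \eqref{e:star} with $F=K_t$. The flux term vanishes identically, because $J_t\cdot\nabla K_t=0$. Therefore
$$\Big|\int g\,(P_sK_t-K_t)\,d\mu\Big|\lesssim r^{2-\beta}E_t=r^{2-3\beta/2}(\log(1/t))^2 ,$$
which tends to $0$ as $t\to0$. So $P_sK=K$ a.e. Since $2-\beta>\beta/2$, Lemma \ref{L:const} shows that $K$ is constant. We may assume that $K=0$.

Let $\varphi_r$ be a smooth mollifier at scale $r$. For $u\in L^1$, an integration by parts and \eqref{e:K} give
$$\Big|\int uJ_t\Big|\lesssim r^{1-\beta}\|u-\varphi_r*u\|_1+r^{2-\beta}\|\nabla\varphi_r*u\|_1\lesssim r^{1-\beta-d}\int_{|z|\le r}\|u(\cdot+z)-u\|_1\,dz .$$
By \eqref{e:L1}, the flux term in \eqref{e:star} for $F(x)=x_1$ is then $O(tr^{1-\beta}E_t)=O(rE_t)$, which tends to $0$. Hence $P_sF=F$ a.e., and this again contradicts Lemma \ref{L:const}.
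\end{proof}

\noindent{\bf Proof of Theorem \ref{T:main}.}
Brownian motion gives $2\in\sW_d$. The other exponents claimed are obtained from Theorem \ref{T:drift} with $\phi(r)=r^2\wedge r^\beta$, and Proposition \ref{P:limit}. Propositions \ref{P:two} and \ref{P:plane} give the reverse inclusions. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{T:phi}.}
The first assertion is Proposition \ref{P:phi}. The second follows from Propositions \ref{P:limit} and \ref{P:plane}. \qed

\section{An application}\label{S:6}

We show that the mixed estimate $\HK(\phi_c,\phi_j)$ of \cite[Definition 1.11]{CKW} occurs on $\bR^d$ with a local scale function of index less than $2$. The subordination is the one used in \cite[Example 7.2]{CKW}.

\begin{example}[Superdiffusion with jumps]
Let $\beta\in\sW_d$, and let $X$ satisfy $\HK(\beta)$. Take $0<\alpha<\beta$, and let $\xi$ be an independent stable subordinator of index $\theta=\alpha/\beta$. The process $X_{t+\xi_t}$ has density $q(t,x,y)=\bE\,p(t+\xi_t,x,y)$. Put $r=|x-y|$, $T=t\vee t^{1/\theta}$ and $g(t,r)=t^{-d/\beta}\exp(-(r^\beta/t)^{1/(\beta-1)})$. Then
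$$c\,\Big(T^{-d/\beta}\wedge\big(g(ct,r)+tr^{-d-\alpha}\big)\Big)\le q(t,x,y)\le C\,\Big(T^{-d/\beta}\wedge\big(g(Ct,r)+tr^{-d-\alpha}\big)\Big).$$
This is $\HK(\phi_c,\phi_j)$ with $\phi_c(r)=r^\beta$ and $\phi_j(r)=r^\alpha$.

To check it, recall that the density of $\xi_t$ is at most $Cts^{-1-\theta}$, with a matching lower bound for $s\ge t^{1/\theta}$. Also $\bE\,\xi_t^{-d/\beta}\lesssim t^{-d/\alpha}$, which gives $q\lesssim T^{-d/\beta}$. The event $\{\xi_t\le t\}$ contributes at most $Cg(Ct,r)$. Its complement contributes at most $C\int_0^\infty g(Cs,r)ts^{-1-\theta}ds\lesssim tr^{-d-\alpha}$.

For the lower bound, the event $\{t^{1/\theta}/2\le\xi_t\le t^{1/\theta}\}$ gives $q\ge cg(cT,r)$, which settles the case $r^\beta\le T$. If $r^\beta>T$, the event $\{r^\beta\le\xi_t\le2r^\beta\}$ gives $q\ge ctr^{-d-\alpha}$. This suffices, because $T=t$ when $t\le1$, while $g(ct,r)\lesssim tr^{-d-\beta}\le tr^{-d-\alpha}$ when $t\ge1$.
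\end{example}

\end{document}
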